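\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=15cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dist}{dist}

\title{Projected images of fractal cubes in algebraic directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A fractal cube is obtained by cutting a $d$-dimensional cube into $k^d$ equal cubes, keeping some of them, and iterating. We prove that if more than $k^{d-1}$ cubes are kept, then its projection along any vector with rationally independent algebraic coordinates has positive measure. For every algebraic direction, we determine which self-similar measures on a fractal cube have an absolutely continuous projection, apart from the case of $k^{d-1}$ equal weights, which belongs to the theory of self-affine tiles. For every irrational algebraic direction, we find the sharp dimension threshold for positive measure of the projected set. As an application, we give a fractal cube in $\RR^3$ with ten digits and an explicit shadow that has positive area and no interior point.
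\end{abstract}

\section{Introduction}

The Sierpinski tetrahedron is built from four of the eight half-size cubes in a cube. Tsuiki \cite{Ts} found all the directions in which it casts a shadow of positive area, and solved the same problem for all layered fractal imaginary cubes. These directions are rational. His method, which develops that of Kenyon \cite{Ke}, depends on having exactly $k^2$ maps of ratio $1/k$. A shadow of positive area is then a self-affine tile, and the criterion of Lagarias and Wang \cite{LW} applies.

Suppose that we keep a fifth cube. The dimension now exceeds two, so almost every shadow has positive area by the Marstrand--Mattila theorem \cite{Ma}. That theorem does not tell us what happens in a given direction, such as $(1,\sqrt2,\sqrt3)$. The theory of tiles does not tell us either, because the pieces of the shadow overlap. In this paper we answer the question for algebraic directions in every dimension, leaving out only the critical cases.

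For planar self-similar sets of dimension greater than one, Shmerkin and Solomyak \cite{SS} showed that the directions of null projection form a set of dimension zero. Simon and V\'ag\'o \cite{SV} showed that the natural measure on the Sierpinski carpet can have a singular projection even in an irrational direction. Recently, Jiang and Xi \cite{JX} proved that a self-similar measure on a planar base-$k$ set with non-collinear digits has an $L^2$ projection at an algebraic irrational slope exactly when its weights satisfy $\sum p_a^2<1/k$. Sharp criteria are also known for algebraic Bernoulli convolutions on the line; see Cheng, Fang, Ma and Zhang \cite{CF1,CF2} and the concurrent work cited there. In dimension $d\ge3$, Jin and Sahlsten \cite{JS} treat every projection when the rotations of the system are dense in $SO(d)$. Fractal cubes have no rotations.

Our results go beyond \cite{JX} in three ways. They hold in all dimensions. They locate the threshold for absolute continuity itself, which is given by Shannon entropy. They also cover directions that are irrational but satisfy some rational relations. Such directions first occur for $d=3$, and for them the answer is not determined by the dimension of the set.

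The general plan comes from \cite{JX,CF1,CF2}. One counts frequencies with few nonzero digits by combining Shmerkin's theorem on $L^q$ dimensions, the Subspace Theorem, and a superposition of randomly shifted expansions. The idea of reconstructing an expansion from selected intervals also appears in \cite{CF2}. We sort the expansions into few classes, each determined by one fixed small set of positions (Lemma~\ref{lem:classes}). We then show that only the weights near those positions matter (Proposition~\ref{prop:super}). This allows the weights to be random, and one theorem on random weights gives both the entropy threshold and the partially rational directions.

Section~\ref{sec:cubes} fixes notation and Section~\ref{sec:results} states the results. Section~\ref{sec:radix} contains the counting argument, and Section~\ref{sec:proofs} deduces the main theorems. Section~\ref{sec:end} lists what remains open.

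\section{Fractal cubes and directions}\label{sec:cubes}

Let $d,k\ge2$ and let $D\subset\{0,\dots,k-1\}^d$ be nonempty. The \emph{fractal cube} with digit set $D$ is
\[
F=\Big\{\sum_{j\ge1}k^{-j}a_j \;\Big|\; a_j\in D\Big\}.
\]
It satisfies $F=(F+D)/k$ and has Hausdorff dimension $\log_k|D|$. Let $p=(p_a)_{a\in D}$ be a probability vector with positive entries, and put $H(p)=-\sum p_a\log p_a$. The \emph{self-similar measure} $\mu$ is the law of the above series when the $a_j$ are independent with law $p$. Its Fourier transform is
\[
\widehat\mu(\xi)=\prod_{j\ge1}\sum_{a\in D}p_a\,e^{-2\pi i\,a\cdot\xi/k^j}.
\]

For $v\in\RR^d\setminus\{0\}$, let $\pi_v$ be the orthogonal projection onto the hyperplane $v^\perp$. Positive measure and absolute continuity of projections refer to Lebesgue measure on $v^\perp$.

\begin{definition}
The vector $v$ is \emph{algebraic} if its coordinates are algebraic numbers. Its \emph{rational hull} $V$ is the smallest linear subspace that is spanned by rational vectors and contains $v$. Its \emph{rank} is $r=\dim V$.
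\end{definition}

Thus $r=1$ for a rational direction, and $r=d$ when the coordinates of $v$ are linearly independent over $\QQ$. We fix a linear map $\psi:\RR^d\to\RR^{d-r}$ with kernel $V$ and $\psi(\ZZ^d)=\ZZ^{d-r}$. The \emph{slices} of $F$ parallel to $V$ are
\[
F_y=F\cap\psi^{-1}(y),\qquad y\in\RR^{d-r}.
\]
If $r=d$, the only slice is $F$, and we give the point $\RR^0$ measure one. Since $\psi\circ\pi_v=\psi$, the sets $\pi_vF_y$ are the sections of $\pi_vF$ by parallel $(r-1)$-planes.

\section{Main results}\label{sec:results}

\begin{theorem}\label{thm:measure}
Let $v$ be algebraic. Assume that $p$ is not the uniform distribution on exactly $k^{d-1}$ digits. Then $\pi_v\mu$ is absolutely continuous if and only if both of the following hold:
\begin{itemize}
\item[(a)] $H(p)>(d-1)\log k$;
\item[(b)] $\widehat\mu(\xi)=0$ for every $\xi\in\ZZ^d\setminus\{0\}$ with $v\cdot\xi=0$.
\end{itemize}
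If $v$ has rank $d$ and $\sum p_a^2<k^{-(d-1)}$, then $\pi_v\mu$ has a density in $L^2$.
\end{theorem}

Condition (b) is empty when $v$ has rank $d$. For smaller rank it is restrictive, and the set $\pi_vF$ can have positive measure although (b) fails. For sets we have the following criterion.

\begin{theorem}\label{thm:set}
Let $v$ be algebraic of rank $r\ge2$.
\begin{itemize}
\item[(a)] If $\dim_HF_y>r-1$ for a set of $y$ of positive measure, then $\pi_vF$ has positive measure.
\item[(b)] If $\dim_HF_y<r-1$ for almost every $y\in\psi(F)$, then $\pi_vF$ is a null set.
\end{itemize}
\end{theorem}

The case $r=d$ reads as follows.

\begin{corollary}
If $|D|>k^{d-1}$, then $\pi_vF$ has positive measure for every algebraic $v$ whose coordinates are linearly independent over $\QQ$.
\end{corollary}

In particular, adding any one digit to a fractal imaginary cube gives it a shadow of positive area in all these directions. The next corollary illustrates intermediate rank.

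\begin{corollary}\label{cor:layers}
Let $d=3$ and $v=(1,t,0)$, where $t$ is algebraic and irrational. Let $n_i$ be the number of digits with third coordinate $i$. Then $\pi_vF$ has positive area if $n_0\cdots n_{k-1}>k^k$, and area zero if $n_0\cdots n_{k-1}<k^k$. If $k=3$ and $(n_0,n_1,n_2)=(4,2,4)$, then $\pi_vF$ has positive area and empty interior.
\end{corollary}

\begin{proof}
Here $r=2$ and the slices are horizontal. If some $n_i$ is zero, almost all slices are empty. Otherwise, suppose that the height $y\in[0,1]$ has a unique base-$k$ expansion $0.i_1i_2\ldots$. Then $\dim_HF_y=\lim_m\frac1m\sum_{j\le m}\log_kn_{i_j}$ whenever this limit exists. For almost every $y$ the limit is $\frac1k\log_k(n_0\cdots n_{k-1})$, so Theorem~\ref{thm:set} applies.

In the example the product is $32>27$. Heights whose ternary expansions end in $111\ldots$ are dense in $[0,1]$. Their slices have dimension $\log_32<1$, so the shadow contains no horizontal segment at these heights.
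\end{proof}

For a three-dimensional fractal cube with $k^2$ digits, a shadow has positive area exactly when it has interior \cite{LW}. Corollary~\ref{cor:layers} shows that this equivalence can fail with $k^2+1$ digits. Using a dense set of thin slices to exclude interior goes back to \cite{CJ}, where positive area was obtained for almost every value of a parameter.

\section{Radix expansions near a hyperplane}\label{sec:radix}

In this section $r\ge2$, and $v\in\RR^r$ has algebraic coordinates that are linearly independent over $\QQ$. The norm $|\cdot|$ is the maximum norm. Fix an integer $K\ge4$ and put
\[
U=\ZZ^r\cap(-K/2,K/2]^r.
\]
Every $\xi\in\ZZ^r$ has a unique finite expansion $\xi=\sum_{j\ge0}K^j\xi_j$ with $\xi_j\in U$. The frequencies relevant to projection along $v$ are the points of
\[
\Xi=\{\xi\in\ZZ^r \mid |v\cdot\xi|\le\|v\|_1\}.
\]
We shall prove the following.

\begin{theorem}\label{thm:random}
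Let $z_0,z_1,\dots$ be independent and identically distributed in a finite set. Let $g_j:U\to[0,1]$ be determined by $(z_j,z_{j+1},z_{j+2})$, by a rule that does not depend on $j$. Put $Z_j=\sum_{u\in U}g_j(u)$. Suppose that
\[
g_j(0)=1,\qquad \EE\,g_j(u)<1\ \ (u\ne0),\qquad \EE\log Z_j<\log K.
\]
Then almost surely $\sum_{\xi\in\Xi}\prod_{j\ge0}g_j(\xi_j)<\infty$.
\end{theorem}

For a word $x=x_0\cdots x_{n-1}$ of integer vectors, write $[x]=\sum_tK^{n-1-t}x_t$. Its \emph{support} is $\{t\mid x_t\ne0\}$, and $\wt(x)$ is the size of the support. Intervals of positions are intervals of integers, and their length is their cardinality.

Put $C_1=2\|v\|_1$. A word over $U$ is a \emph{path} if each of its prefixes $x'$ satisfies $|v\cdot[x']|\le C_1$. Since $|[x]|\le\frac23K^n$ for $x\in U^n$, the expansion of a point of $\Xi$, read from its most significant digit, is a path. It remains one if leading zeros are added.

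\begin{definition}
A set $\Gamma$ of positions \emph{controls} a family of words of equal length if any two distinct members first differ at a position in $\Gamma$.
\end{definition}

\subsection{Small controlling sets}

We use the following case of the Subspace Theorem of Schmidt and Schlickewei \cite[Section 7.2]{BG}. Let $S$ be a finite set of primes and let $\delta>0$. Let $L_1,\dots,L_e$ be linearly independent linear forms in $e\ge2$ variables with real algebraic coefficients. Then the nonzero $Y\in\ZZ^e$ with
\[
\prod_{l=1}^e\Big(|L_l(Y)|\prod_{\mathfrak p\in S}|Y_l|_{\mathfrak p}\Big)\le|Y|^{-\delta}
\]
lie in finitely many proper subspaces of $\QQ^e$.

\begin{lemma}\label{lem:arith}
For every $J$ the following holds for all large $n$. If $y\in(U-U)^n$, $y_0\ne0$ and $|v\cdot[y]|\le2C_1$, then the support of $y$ cannot be covered by at most $J$ intervals of total length at most $n/(4r)$.
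\end{lemma}

\begin{proof}
Suppose that there is a sequence of counterexamples with $n\to\infty$. For large $n$, each has a position $t\le n/2-1$ with $y_t=0$. All coordinates of its letters have absolute value at most $K-1$. Hence $[y_0\cdots y_{t-1}]\ne0$, and
\[
|[y]|\ge K^{n-t}-K^{n-1-t}\ge K^{n/2}.
\]

Take the covering intervals to be disjoint, with lengths $h_1,\dots,h_J\ge0$. Then $[y]=\sum_jK^{a_j}\eta_j$, where $a_j\ge0$, $\eta_j\in\ZZ^r$ and $|\eta_j|<K^{h_j}$. Let $X\in\ZZ^{rJ}$ list the coordinates of the vectors $K^{a_j}\eta_j$. Note that $0<|X|<K^n$.

Choose a rational subspace $E$ of least dimension that contains infinitely many terms of the sequence of vectors $X$, and keep only those terms. Among the $rJ$ coordinate functions, choose $Y_1,\dots,Y_e$ forming a coordinate system on $E$. There are fixed $c_l\in\QQ^r$ with $[y]=\sum_lc_lY_l$. After relabelling and passing to a subsequence, $c_1\ne0$ and $|Y_1|\ge cK^{n/2}$ for some $c>0$. The form
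\[
L(Y)=\sum_l(v\cdot c_l)Y_l=v\cdot[y]
\]
is bounded on the sequence, and $v\cdot c_1\ne0$ by rational independence. This is impossible if $e=1$.

If $e\ge2$, let $S$ be the set of primes dividing $K$. A coordinate $Y_l$ of $K^{a_j}\eta_j$ satisfies $|Y_l|\prod_{\mathfrak p\in S}|Y_l|_{\mathfrak p}\le K^{h_j}$. For the forms $L,Y_2,\dots,Y_e$, the product in the Subspace Theorem is therefore at most
\[
\frac{|L(Y)|}{|Y_1|}\,K^{r\sum h_j}=O(K^{-n/4}).
\]
This is less than $|Y|^{-1/5}$ for large $n$. So infinitely many terms lie in one proper rational subspace of $E$, contrary to the choice of $E$.
\end{proof}

Let $\mathcal P_{n,w}$ be the set of paths $x\in U^n$ with $x_0\ne0$ and $\wt(x)=w$.

\begin{lemma}\label{lem:classes}
For every $\varepsilon>0$ there are $\ell$ and $n_0$ such that, whenever $n\ge n_0$ and $\mathcal P_{n,w}\ne\emptyset$, the following hold.
\begin{itemize}
\item[(1)] $\log n\le\varepsilon w$.
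\item[(2)] $\mathcal P_{n,w}$ can be partitioned into at most $e^{\varepsilon w}$ classes, each controlled by a union of at most $\varepsilon w$ intervals of length at most $\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $A=8r+1$ and fix a large integer $h$. For a dyadic interval $I=[m2^i,(m+1)2^i)$ of level $i\ge h$, put $I^+=[m2^i,(m+A)2^i)$. Call $I$ \emph{light} for a path $x\in U^n$ if $I^+\subset[0,n)$ and the support of $x$ meets at most $2^h$ dyadic intervals of level $i-h$ in $I^+$. Otherwise call it \emph{heavy}. We claim that there is $i_0\ge h$ with the following property.
\begin{equation}\label{eq:light}
\text{Two paths cannot first differ in an interval of level $\ge i_0$ that is light for both.}
\end{equation}
Indeed, suppose that they first differ at $t\in I$. Their difference $y$, from $t$ to the end of $I^+$, has length at least $8r2^i$ and satisfies $|v\cdot[y]|\le2C_1$. Its support is covered by at most $2^{h+1}$ intervals of total length at most $2^{i+1}$. For large $i$ this contradicts Lemma~\ref{lem:arith}.

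Let $x\in\mathcal P_{n,w}$. Let $N_i$ count its heavy intervals $I$ of level $i$ with $I^+\subset[0,n)$. Let $B_i$ count the dyadic intervals of level $i$ that meet its support. For an interval $I$ counted by $N_i$, the contribution of $I^+$ to $B_{i-h}-B_i$ exceeds $2^h-A$. Every interval of level $i$ contributes a nonnegative amount and lies in at most $A$ of the sets $I^+$. Thus $(2^h-A)N_i\le A(B_{i-h}-B_i)$. The sum telescopes, and since $B_i\le w$ we get
\begin{equation}\label{eq:tel}
\sum_{i\ge i_0}N_i\le\varepsilon_hw,\qquad \varepsilon_h=\frac{Ah}{2^h-A}.
\end{equation}

Apply \eqref{eq:light} to $x$ and the zero word. It shows that $[0,2^i)$ is heavy for $x$ whenever $i\ge i_0$ and $A2^i\le n$. Hence $\log_2n\le2\varepsilon_hw$ for large $n$. As $\varepsilon_h\to0$ when $h\to\infty$, this proves (1).

For (2), take as root the smallest dyadic interval containing $[0,n)$. It is heavy. Let $\mathcal T(x)$ be the tree of dyadic intervals of level at least $i_0$ that meet $[0,n)$ and are heavy, together with all their ancestors up to the root being heavy. At each level, at most $A$ intervals $I$ meet $[0,n)$ and have $I^+\not\subset[0,n)$. So by \eqref{eq:tel}, for large $n$ the tree has at most
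\[
\varepsilon_hw+2A\log_2n\le(1+4A)\varepsilon_hw
\]
vertices. There are at most $4^m$ rooted binary trees with at most $m$ vertices. Choose $h$ with $(1+4A)\varepsilon_h\log4\le\varepsilon$, and partition $\mathcal P_{n,w}$ according to the tree.

For one class, let $\Gamma$ be the part of $[0,n)$ covered by the vertices of level $i_0$, and put $\ell=2^{i_0}$. Suppose that $t\notin\Gamma$. Descend from the root towards $t$ until the first interval outside the tree. This interval has level at least $i_0$ and is light for every member of the class. By \eqref{eq:light}, no two members first differ at $t$.
\end{proof}

\subsection{Weighted counting}

Fix $b\ge1$, and put $\A=U^b$ and $Q=K^b$. A word over $\A$ is also a word over $U$, which gives a meaning to $[x]$ and to being a path. In this subsection, positions and lengths are counted in letters of $\A$. Let
\begin{equation}\label{eq:omega}
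\omega:\A\to(0,1],\qquad \omega(0)=1,\qquad Z:=\sum_{u\in\A}\omega(u)<Q.
\end{equation}

We use Shmerkin's theorem \cite[Theorem 6.2 and Lemma 1.7]{Sh} in the following form. Let $\nu$ be a self-similar measure on $\RR$ with common ratio $1/Q$ and all weights at most $Q^{-s}$, where $0<s\le1$. Suppose that, for some $C$ and all $m$, distinct words of length $m$ give translations at least $Q^{-Cm}$ apart. Then the $L^q$ dimension of $\nu$ is at least $s$ for all $q>1$. Consequently $\sup_x\nu(B(x,\delta))=O(\delta^{s'})$ as $\delta\to0$, for every $s'<s$.

\begin{lemma}\label{lem:length}
For every $\eta>0$ there is $C_\eta\ge1$ such that, for all $m\ge1$ and $z\in\RR$,
\[
\sum_{y\in\A^m,\ |v\cdot[y]-z|\le1}\ \prod_t\omega(y_t)\le C_\eta e^{\eta m}.
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the law of $\sum_{j\ge1}Q^{-j}\,v\cdot[u_j]$, where the $u_j$ are independent with law $\omega/Z$. Distinct words in $\A^m$ have distinct values $[y]\in\ZZ^r$, of norm at most $Q^m$. So Liouville's inequality gives the required separation, and Shmerkin's theorem applies with $Q^s=Z$. The cylinders of the words in the sum all lie in one interval of length $O(Q^{-m})$. Hence $Z^{-m}$ times the sum is $O(Q^{-s'm})$ for every $s'<s$.
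\end{proof}

We now replace the length in this bound by the number of nonzero letters. At the same time we discard all weights far from a controlling set.

\begin{proposition}\label{prop:super}
For every $\tau>0$ there are $L$ and $C$ with the following property. Let $n,w\ge1$. Let $\C\subset\A^n$ be a family of paths, each with at most $w$ nonzero letters, controlled by a set $\Gamma\subset[0,n)$ with $|\Gamma|\le w$. Then
\[
\sum_{x\in\C}\Omega(x)\le Ce^{\tau w},\qquad\text{where}\quad \Omega(x)=\prod_{t:\ \dist(t,\Gamma)\le L}\omega(x_t).
\]
\end{proposition}

\begin{proof}
The parameters $\delta\in(0,1/4)$, $\eta>0$ and the integer $L$ will be chosen in this order. Let $W$ be the sum to be estimated, and assume $W>0$. Put $M=\max\{1,\lfloor\delta n/w\rfloor\}$. Then
\[
n/M\le2w/\delta,\qquad M|\Gamma|\le n,\qquad M(M-1)w^2\le\delta^2n^2.
\]

\emph{Choice of shifts.} Choose $x^1,\dots,x^M\in\C$ independently with law $\Omega/W$. Let $S_i$ be the union of $\Gamma$ and the support of $x^i$, so that $|S_i|\le2w$. For shifts $s_1,\dots,s_M\in[0,n)$ put
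\[
B=\sum_{i\ne i'}|(S_i+s_i)\cap(S_{i'}+s_{i'})|.
\]
For independent uniform shifts, the mean of $B$ is at most $4\delta^2n$. Fix shifts for which its mean over the words is at most $4\delta^2n$. Call a tuple $(x^i)$ \emph{admissible} if $B\le8\delta^2n$. By Markov's inequality,
\begin{equation}\label{eq:markov}
W^M\le2\sum_{\text{admissible}}\ \prod_i\Omega(x^i).
\end{equation}

\emph{Encoding.} Copy $i$ has the letter $x^i_{t-s_i}$ at time $t\in[s_i,s_i+n)$, and the letter $0$ at earlier times. Cut $[0,2n)$ at the multiples of $L$ and at the points $s_i+n$. The number $N$ of resulting intervals satisfies $2n/L\le N\le2n/L+2M$. Call copy $i$ \emph{live} on such an interval $I$ if $\Gamma+s_i$ meets $I$. In that case it has a letter at every time in $I$. If $m_I$ copies are live on $I$, then $\sum_Im_I\le M|\Gamma|\le n$. These notions do not depend on the tuple.

Say that copy $i$ is \emph{involved} at $t\in I$ if it is live on $I$ and $t-s_i\in S_i$. A \emph{collision} is a time at which at least two copies are involved. The \emph{record} of a tuple lists its collisions and, at each of them, the letters of the involved copies in order of index. For an admissible tuple it contains at most $B_0=\lfloor8\delta^2n\rfloor$ letters. The number of such records is at most
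\[
\binom{2n+B_0}{B_0}|\A|^{B_0}\le\exp\big(C_2\,\delta^2\log(1/\delta)\,n\big),
\]
where $C_2$ depends only on $|\A|$. Define $y\in\A^{2n}$ as follows. If exactly one copy is involved at $t$, let $y_t$ be its letter. Otherwise let $y_t=0$. Each nonzero $y_t$ comes from a position within distance $L$ of $\Gamma$, so
\begin{equation}\label{eq:weights}
\prod_i\Omega(x^i)\le\prod_t\omega(y_t).
\end{equation}

The record and the letters $y_0,\dots,y_t$ determine all copies up to time $t$. To see this, suppose that two tuples have the same record, agree before $t$, and have the same $y_t$. Since $\Gamma$ controls $\C$, the copies with $t-s_i\notin\Gamma$ agree at $t$. The other copies are involved in both tuples. So the same copies are involved in both. Their letters are given by the record if $t$ is a collision, and by $y_t$ if it is not.

\emph{Counting.} Fix a record, and fix $y$ before the interval $I$. Then all copies are known before $I$. For each copy live on $I$, write down the path inequality for its prefix ending at the end of $I$, and add these inequalities. On $I$, the sum of the letters of the live copies equals $y_t$ except at collisions, where it is known from the record. Hence
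\[
|v\cdot[y|_I]-z|\le C_1m_I
\]
for a number $z$ that is already determined. By Lemma~\ref{lem:length}, the possible words $y|_I$ have total weight at most $(1+C_1m_I)C_\eta e^{\eta|I|}$. By concavity of the logarithm,
\[
\sum_I\log(1+C_1m_I)\le N\log(1+C_1n/N)\le N\log(1+C_1L).
\]
Put $\lambda=\log(C_\eta(1+C_1L))$. Summing over the intervals successively and using \eqref{eq:markov} and \eqref{eq:weights}, we obtain
\[
M\log W\le\log2+C_2\delta^2\log(1/\delta)\,n+2\eta n+(2n/L+2M)\lambda.
\]
Therefore
\[
\log W\le\Big(2C_2\delta\log\frac1\delta+\frac{4\eta}{\delta}+\frac{4\lambda}{\delta L}\Big)w+2\lambda+\log2.
\]
Choose $\delta$, then $\eta$, then $L$, so that each term in the bracket is at most $\tau/3$.
\end{proof}

\subsection{Random weights}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
We identify a path in $\mathcal P_{n,w}$ with its value $\xi$, and label its positions by the exponents $j$ of $K$. Put $G(\xi)=\prod_jg_j(\xi_j)$. The functions $g_j$ with $j$ in one residue class modulo $3$ are independent, and some residue class contains at least a third of the support of $\xi$. So there is $c_0>0$ with
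\begin{equation}\label{eq:decay}
\EE\,G(\xi)\le e^{-c_0w}\qquad(\xi\in\mathcal P_{n,w}).
\end{equation}

\emph{Block weights.} Choose $\gamma\in(0,1/3]$ with $\EE\log Z_j\le(1-3\gamma)\log K$, and put $\alpha=\gamma/r$. A \emph{$b$-block} is an interval $B=[mb,(m+1)b)$ of exponents. Let $B^\circ$ be $B$ without its last two elements. Call $B$ \emph{typical} if $\prod_{j\in B^\circ}Z_j\le K^{(1-2\gamma)b}$. The families $(g_j)_{j\in B^\circ}$ for different $b$-blocks are independent. Hoeffding's inequality, applied to the three residue classes, gives $c>0$ such that a $b$-block is atypical with probability at most $e^{-cb}$ for all large $b$.

For $u\in U^b$, indexed by a block $B$, define
\[
a_b(u)=\EE\Big[\one_{\{B\text{ typical}\}}\prod_{j\in B^\circ}g_j(u_j)\Big],\qquad
\omega_b(u)=\max\{a_b(u)^{1-\alpha},K^{-r\wt(u)}\}.
\]
We have $\sum_ua_b(u)\le K^{2r+(1-2\gamma)b}$. H\"older's inequality gives
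\[
\sum_u\omega_b(u)\le K^{2r+(1-\gamma)b}+2^b<K^b
\]
for large $b$. So $\omega_b$ satisfies \eqref{eq:omega}.

\emph{Choice of scales.} Choose $\tau>0$ with $(5+2r\log K)\tau\le\alpha c_0/2$. Put $\varepsilon=\min\{\tau,c\tau/8,1/4\}$ and $N=\lceil1/\tau\rceil$. Take $\ell$ and $n_0$ from Lemma~\ref{lem:classes}. Choose $b_1\ge\ell$ large enough for the estimates above. Given $b_i$, let $L_i$ be the integer supplied by Proposition~\ref{prop:super} for $\omega_{b_i}$ and $\tau$, and put $b_{i+1}=(L_i+2)b_i$. We do this for $1\le i\le N$.

Let $n\ge n_0$, and consider a class in $\mathcal P_{n,w}$ with controlling set $\Gamma$. The $N$ sets
\[
\{j\mid b_i<\dist(j,\Gamma)\le b_{i+1}\}
\]
are disjoint. So each member of the class has at most $\tau w$ nonzero digits in one of them. Subdivide the class according to the least such $i$. This divides $\mathcal P_{n,w}$ into at most $Ne^{\varepsilon w}$ subclasses, none of which depends on $(z_j)$.

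Fix a subclass $\C$ with index $i$, and put $b=b_i$. Call a $b$-block \emph{near} if it contains a position within distance $b$ of $\Gamma$. As $\ell\le b$, there are at most $4\varepsilon w$ near blocks. Let $E_\C$ be the event that at most $\tau w/b$ of them are atypical. Its complement has probability at most $2^{4\varepsilon w}e^{-c\tau w}$. Summing over the subclasses of $\mathcal P_{n,w}$ gives
\begin{equation}\label{eq:events}
\sum_\C\mathbb P(E_\C^{\,c})\le Ne^{-c\tau w/2}.
\end{equation}

\emph{The sum over a subclass.} Let $\mathcal S$ range over the sets of at most $\tau w/b$ near blocks. For $\xi\in\C$, independence gives
\[
\EE[\one_{E_\C}G(\xi)]\le\sum_{\mathcal S}\ \prod_{B\text{ near},\ B\notin\mathcal S}a_b(\xi|_B).
\]
Take the geometric mean of this bound and \eqref{eq:decay}, with exponents $1-\alpha$ and $\alpha$. Since $t\mapsto t^{1-\alpha}$ is subadditive,
\begin{equation}\label{eq:mean}
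\EE[\one_{E_\C}G(\xi)]\le e^{-\alpha c_0w}\sum_{\mathcal S}\ \prod_{B\text{ near},\ B\notin\mathcal S}\omega_b(\xi|_B).
\end{equation}

After adding leading zeros, regard the members of $\C$ as paths over $U^b$. They are controlled by the blocks meeting $\Gamma$, of which there are at most $2\varepsilon w\le w$. Let $\Omega(\xi)$ be the corresponding product in Proposition~\ref{prop:super}. Consider the blocks that occur in $\Omega(\xi)$ but not in the product in \eqref{eq:mean}. Those in $\mathcal S$ contain at most $\tau w$ positions in all. The others are not near, so their positions satisfy $b_i<\dist(j,\Gamma)\le b_{i+1}$. Together these blocks contain at most $2\tau w$ nonzero digits of $\xi$. Since $K^{-r\wt(u)}\le\omega_b(u)\le1$, the product in \eqref{eq:mean} is at most $K^{2r\tau w}\Omega(\xi)$.

Apply Proposition~\ref{prop:super}, with $C$ the largest of the constants for $b_1,\dots,b_N$. Summing over the subclasses of $\mathcal P_{n,w}$, we get
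\begin{equation}\label{eq:total}
\sum_\C\sum_{\xi\in\C}\EE[\one_{E_\C}G(\xi)]
\le Ne^{\varepsilon w}\,e^{-\alpha c_0w}\,2^{4\varepsilon w}K^{2r\tau w}\,Ce^{\tau w}
\le NCe^{-\alpha c_0w/2}.
\end{equation}

By Lemma~\ref{lem:classes}(1), the least $w$ with $\mathcal P_{n,w}\ne\emptyset$ grows faster than any multiple of $\log n$. So both \eqref{eq:events} and \eqref{eq:total} are summable over the pairs $(n,w)$ that occur. By the Borel--Cantelli lemma, almost surely only finitely many of the events $E_\C$ fail. Also $\sum_\C\sum_{\xi\in\C}\one_{E_\C}G(\xi)$, taken over all subclasses, is almost surely finite. Each subclass is finite, and so is the set of paths with $n<n_0$. The theorem follows.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Digits with varying distributions}

We keep $v\in\RR^r$ as in Section~\ref{sec:radix}. Fix $\sigma\in(r-1,r]$ and $R\ge1$. Let $\mathcal M$ be a finite family of probability measures on $\ZZ^r\cap[-RK,RK]^r$. Call $\rho\in\mathcal M$ \emph{good} if $\sum_a\rho(a)^2\le K^{-\sigma}$ and the differences of points in its support generate a group containing $K\ZZ^r$.

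\begin{proposition}\label{prop:moran}
There are $\varepsilon_0>0$ and $K_0$, depending only on $r,\sigma,R$, such that the following holds for $K\ge K_0$. Let $z_0,z_1,\dots$ be independent and identically distributed in a finite set. Suppose that each pair $(z,z')$ is either marked \emph{bad} or assigned a nonempty list of at most $R$ good measures. Suppose that $(z_0,z_1)$ is bad with probability at most $\varepsilon_0$.

Then almost every sequence $(z_j)$ has this property. Let $\rho_j\in\mathcal M$ belong to the list of $(z_j,z_{j+1})$ whenever that pair is not bad. Let $\nu$ be the law of $\sum_{j\ge0}K^{-j-1}a_j$, where the $a_j$ are independent with laws $\rho_j$. Then $\pi_v\nu$ has a density in $L^2$.
\end{proposition}

\begin{proof}
Put $\varepsilon_0=(\sigma-r+1)/(4r)$. For a good measure $\rho$ and $u\in U$, put
\[
f_\rho(u)=\max_{|\theta|\le2/3}|\widehat\rho((u+\theta)/K)|^2.
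\]
Apply Sobolev's inequality on the cubes $(u+[-1,1]^r)/K$, which cover the torus $2^r$ times. By Parseval's identity, each differentiation of $\widehat\rho$ multiplies its $L^2$ norm by at most $2\pi RK$. We obtain the large sieve bound
\[
\sum_uf_\rho(u)\le CK^r\sum_a\rho(a)^2\le CK^{r-\sigma},\qquad C=C(r,R)\ge1.
\]
Call $j$ bad if $(z_j,z_{j+1})$ is bad, and put $f_j=1$ in that case. Otherwise let $f_j$ be the maximum of $f_\rho$ over the list.

Let $\zeta=\xi+\theta_0$, where $\xi\in\ZZ^r$ and $|\theta_0|\le1/2$. Define $\theta_{j+1}=(\xi_j+\theta_j)/K$. By induction, $|\theta_j|\le2/3$ and $\theta_j\equiv\zeta/K^j$ modulo $\ZZ^r$. Thus
\[
|\widehat\nu(\zeta)|^2=\prod_{j\ge0}|\widehat{\rho_j}(\theta_{j+1})|^2\le\prod_{j\ge0}f_j(\xi_j).
\]

If $\rho$ is good and $|\widehat\rho(\theta)|=1$, then $\theta$ has integer inner product with every difference of support points, so $K\theta\in\ZZ^r$. If $\xi_j\ne0$, then $K\theta_{j+2}\equiv\theta_{j+1}$ is at distance at least $1/(3K)$ from $\ZZ^r$. By compactness and the finiteness of $\mathcal M$, there is $\beta\in(0,1)$ such that $|\widehat{\rho_{j+1}}(\theta_{j+2})|^2\le\beta$ whenever $\xi_j\ne0$ and $j+1$ is not bad. This gives a second bound for the product. A geometric mean of the two bounds gives $|\widehat\nu(\zeta)|^2\le\prod_jg_j(\xi_j)$, where
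\[
g_j(u)=\begin{cases}
\beta^{\varepsilon_0}f_j(u)^{1-\varepsilon_0}&\text{if $u\ne0$ and $j+1$ is not bad},\\
f_j(u)^{1-\varepsilon_0}&\text{otherwise.}
\end{cases}
\]

We have $g_j(0)=1$ and $\EE g_j(u)<1$ for $u\ne0$. Always $Z_j\le K^r$. If $j$ is not bad, H\"older's inequality gives $Z_j\le RCK^{r\varepsilon_0+r-\sigma}$. Hence, for large $K$,
\[
\EE\log Z_j\le(2r\varepsilon_0+r-\sigma)\log K+\log(RC)<\log K.
\]
The unit cubes centred at the points of $\Xi$ cover $v^\perp$. So Theorem~\ref{thm:random} shows that $\int_{v^\perp}|\widehat\nu|^2<\infty$ for almost every $(z_j)$, whatever the choice of the $\rho_j$. The Fourier transform of $\pi_v\nu$ is the restriction of $\widehat\nu$ to $v^\perp$, and Plancherel's theorem finishes the proof.
\end{proof}

We return to the notation of Section~\ref{sec:cubes} and explain how this applies to slices. For $a=a_1\cdots a_m\in D^m$, put $\langle a\rangle=\sum_ik^{m-i}a_i$. Distinct words of equal length have distinct values, and we identify a measure on $D^m$ with its image on $\ZZ^d$. Two words of equal length are \emph{parallel} if their values have the same image under $\psi$. There are $O(k^{(d-r)m})$ parallel classes in $D^m$.

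Let $\Lambda\subset V\cap\ZZ^d$ be the group generated by $\langle a\rangle-\langle a'\rangle$ over all parallel pairs. Choose finitely many pairs whose differences generate $\Lambda$, and let $a_*$ be the concatenation of their first members. In a word containing $a_*$ as a consecutive subword, any one of these first members can be replaced by its partner. Therefore:
\begin{equation}\label{eq:gen}
\parbox{0.85\textwidth}{If a parallel class in $D^m$ has a word containing $a_*$, then its differences generate a group containing $k^m\Lambda$.}
\end{equation}

In each application there will be $\sigma>r-1$ such that, for all large $m$, some class in $D^m$ has at least $k^{\sigma m}$ words. This forces $\Lambda$ to have rank $r$. A basis of $\Lambda$ then identifies $(V,\Lambda)$ with $(\RR^r,\ZZ^r)$. The coordinates of $v$ in this basis are algebraic, and they are rationally independent because $V$ is minimal. A measure on a class in $D^m$ can be translated to a measure on $\Lambda$ supported within distance $O(k^m)$ of zero. So Proposition~\ref{prop:moran} applies with $K=k^m$ and with $R$ independent of $m$. Its conclusion is unaffected by these translations and by the change of basis.

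\subsection{Self-similar measures}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
First, (b) holds if and only if $\psi\mu$ is absolutely continuous. Indeed, the reduction of $\psi\mu$ modulo $\ZZ^{d-r}$ is invariant and ergodic under multiplication by $k$. So it is absolutely continuous exactly when it is Haar measure. Its Fourier coefficients are the values of $\widehat\mu$ on $\ZZ^d\cap V^\perp=\ZZ^d\cap v^\perp$.

\emph{Necessity.} Suppose that $\pi_v\mu$ is absolutely continuous. Then so is its linear image $\psi\mu$, which gives (b). Suppose that (a) fails. Then either $H(p)<(d-1)\log k$, or equality holds and $p$ is not uniform. Consider the words of length $n$ with probability at least $k^{-(d-1)n}e^{\sqrt n}$. Their total probability is bounded away from zero for large $n$, by the law of large numbers in the first case and the central limit theorem in the second. There are at most $k^{(d-1)n}e^{-\sqrt n}$ such words, so their projected cubes have total measure $O(e^{-\sqrt n})$. This contradicts absolute continuity. (This is the argument of Ngai and Wang \cite{NW}.)

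\emph{Sufficiency.} Assume (a) and (b). If $r=1$, then $\psi$ and $\pi_v$ have the same kernel and we are done. Let $r\ge2$. Choose $h$ and $\sigma$ with
\[
d-1<h<H(p)/\log k,\qquad r-1<\sigma<h-(d-r).
\]
Put $K=k^m$, let $p^m$ be the product law on $D^m$, and put $\tilde p(a)=\min\{p^m(a),K^{-h}\}$. This measure is positive on every word, and its total mass tends to one by the law of large numbers.

Select the parallel classes that have a word containing $a_*$ and have $\tilde p$-mass at least $K^{\sigma-h}$. The classes failing the first condition have total mass $o(1)$. Those failing the second have total mass $O(K^{d-r+\sigma-h})=o(1)$. On a selected class, the normalized restriction of $\tilde p$ has atoms at most $K^{-\sigma}$. In particular the class has at least $K^\sigma$ words, and the restriction is good by \eqref{eq:gen}. Splitting the rest of $p^m$ into point masses, we get a finite convex combination
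\[
p^m=\sum_zP(z)\rho^z.
\]
Each $\rho^z$ lives on one parallel class, and the good ones have total weight $1-o(1)$.

Fix $m$ large, and let the $z_j$ be independent with law $P$. Assign the list $\{\rho^z\}$ to $(z,z')$ if $\rho^z$ is good, and mark the pair bad otherwise. For $\mathbf z=(z_j)$, let $\mu_{\mathbf z}$ be the law of $\sum_{j\ge0}K^{-j-1}\langle a^j\rangle$, where the words $a^j$ are independent with laws $\rho^{z_j}$. Then $\mu=\EE\,\mu_{\mathbf z}$. Each $\mu_{\mathbf z}$ lives on a single slice $F_{y(\mathbf z)}$, and $y(\mathbf z)$ has law $\psi\mu$. By Proposition~\ref{prop:moran}, $\pi_v\mu_{\mathbf z}$ is almost surely absolutely continuous on the $(r-1)$-plane $v^\perp\cap\psi^{-1}(y(\mathbf z))$.

Let $X\subset v^\perp$ be a Borel null set. By Fubini's theorem and the absolute continuity of $\psi\mu$, its section by that plane is almost surely null. Hence $\pi_v\mu(X)=\EE\,\pi_v\mu_{\mathbf z}(X)=0$.

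Finally, suppose that $r=d$ and $\sum p_a^2=k^{-\sigma}$ with $\sigma>d-1$. Then $D^m$ is a single class, and $p^m$ itself is good for large $m$. Proposition~\ref{prop:moran}, with a constant sequence $(z_j)$, gives the $L^2$ density.
\end{proof}

\subsection{Projected sets}

\begin{proof}[Proof of Theorem~\ref{thm:set}]
Under the hypothesis of (b), almost every section $\pi_vF_y$ is null in its $(r-1)$-plane, so Fubini's theorem applies. If $r=d$, part (a) follows from Theorem~\ref{thm:measure} with equal weights. We prove (a) for $r<d$ by constructing a suitable measure on almost every nonempty slice.

Put $T=\psi(F)$, a compact set of positive measure. For $a\in D^m$ put $\varphi_a(y)=(y+\psi\langle a\rangle)/k^m$. This map depends only on the parallel class of $a$, and $T=\bigcup_{a\in D^m}\varphi_a(T)$.

\emph{Step 1: the boundary of $T$ is null.} We have $\partial T\subset\bigcup_{a\in D}\varphi_a(\partial T)$. So the image of $\partial T$ in the torus $\RR^{d-r}/\ZZ^{d-r}$ is mapped into itself by multiplication by $k$. By ergodicity it has measure zero or one. It is closed and nowhere dense, so it has measure zero.

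\emph{Step 2: almost every slice is large.} Let $N_m(y)$ be the number of words $a\in D^m$ with $y\in\varphi_a(T)$. Their cubes cover $F_y$. By the hypothesis, there is $\sigma_1\in(r-1,r)$ such that
\[
T_0=\Big\{y\in T\;\Big|\;\liminf_m\frac1m\log_kN_m(y)>\sigma_1\Big\}
\]
has positive measure. Let $T_1$ be the union of the sets $\varphi_{aa_*}(T_0)$ over all words $a$. Each $y\in T$ lies in $\varphi_a(T)$ for some word $a$ of any given length. The set $\varphi_{aa_*}(T_0)$ occupies a fixed proportion of the ball about $y$ with radius $\operatorname{diam}\varphi_a(T)$. So $T\setminus T_1$ is null by the Lebesgue density theorem. If $y\in T_1$, then for all large $m$ there are at least $k^{\sigma_1m}$ words $a\in D^m$ that contain $a_*$ and satisfy $y\in\varphi_a(T)$.

\emph{Step 3: a choice that depends on two digits.} Fix $\sigma\in(r-1,\sigma_1)$ and put $K=k^m$. All grid cubes below are half-open. Let $T^{(m)}$ be the union of the grid cubes of side $1/K$ contained in $T$. By Step 1, the measure of $T\setminus T^{(m)}$ tends to zero. There are $O(K^{d-r})$ distinct maps $\varphi_a$ with $a\in D^m$, each of ratio $1/K$. Hence $\bigcup_{a\in D^m}\varphi_a(T\setminus T^{(m)})$ has measure $o(1)$. Moreover, each $y$ lies in $\varphi_a(T)$ for only a bounded number of parallel classes in $D^m$.

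Combine these facts with Step 2. For all $y\in T$ outside a set of measure $o(1)$, there is a parallel class with at least $K^\sigma$ words, one of which contains $a_*$, whose map satisfies $y\in\varphi_a(T^{(m)})$. Now $\varphi_a(T^{(m)})$ is a union of grid cubes of side $K^{-2}$. So the same class works on the whole grid cube of that side containing $y$. Call such a cube \emph{rich}, and choose one such class for it. The uniform measure on this class is good by \eqref{eq:gen}.

Consider the grid cubes of side $K^{-2}$ that meet $T$ and are not rich. Each of them either meets $\partial T$ or lies in the exceptional subset of $T$ just described. So their total measure is $o(1)$.

\emph{Step 4: the measures on the slices.} Let $z_0,z_1,\dots$ be the base-$K$ digits of a uniform point of $[0,1)^{d-r}$. A pair of digits $(z,z')$ specifies a grid cube of side $K^{-2}$ in $[0,1)^{d-r}$. Consider its integer translates that meet $T$. Their number is bounded independently of $m$. There is at least one, since the image of $T$ in the torus is closed, has positive measure, and is mapped into itself by multiplication by $k$. If all these translates are rich, assign to $(z,z')$ the list of their good measures. Otherwise mark the pair bad. By Step 3, the probability of a bad pair is $o(1)$. Fix $m$ large enough for Proposition~\ref{prop:moran}.

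Given $y_0\in T$, define $\rho_j$ and $y_{j+1}\in T$ recursively. If $y_j$ lies in a rich cube, let $\rho_j$ be the uniform measure on its chosen class. Otherwise let $\rho_j$ be the point mass on any $a\in D^m$ with $y_j\in\varphi_a(T)$. In both cases put $y_{j+1}=\varphi_a^{-1}(y_j)$, where $a$ is in the support of $\rho_j$.

We have $y_j\equiv K^jy_0$ modulo $\ZZ^{d-r}$. So if $(z_j)$ is the digit sequence of the fractional part of $y_0$, then $\rho_j$ is in the list of $(z_j,z_{j+1})$ unless that pair is bad. For independent words $a^j$ with laws $\rho_j$, the law of $\sum_jK^{-j-1}\langle a^j\rangle$ is supported on $F_{y_0}$. By Proposition~\ref{prop:moran}, $\pi_vF_{y_0}$ has positive $(r-1)$-dimensional measure for almost every $y_0\in T$. Fubini's theorem gives (a).
\end{proof}

\section{Concluding remarks}\label{sec:end}

Theorem~\ref{thm:measure} leaves out $k^{d-1}$ equal weights, and Theorem~\ref{thm:set} leaves out slices of dimension exactly $r-1$. The results of \cite{Ke,Ts} concern these critical cases, where the arrangement of the digits matters. The exclusion in Theorem~\ref{thm:measure} is needed: the natural measure on a fractal imaginary cube fails (a), yet it projects along a coordinate axis to Lebesgue measure on a square.

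Some arithmetic hypothesis on $v$ is also needed in Theorem~\ref{thm:measure}, by the examples in \cite{SV}. We have not decided whether Theorem~\ref{thm:set} holds for all real directions. Nor have we decided whether the projected set has interior when $v$ is algebraic of rank $d$ and $|D|>k^{d-1}$. Corollary~\ref{cor:layers} shows that interior can fail at smaller rank.

Finally, we projected along a single vector. The frequencies then lie near a hyperplane, so Lemma~\ref{lem:length} needs Shmerkin's theorem only on the line, however large $d$ is. Projections along subspaces of higher dimension would require a version of that lemma for several linear forms.

\end{document}
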